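# Asymptotics of periodic Riemannian metrics on nilpotent covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burago proved that the universal cover of a Riemannian torus is at finite Gromov–Hausdorff distance from its asymptotic cone. We show that, among groups of polynomial growth, this property characterizes the virtually abelian ones. Every closed manifold whose fundamental group has polynomial growth and is not virtually abelian carries a real-analytic metric whose universal cover is not roughly isometric to any sub-Finsler nilpotent Lie group. It also carries two smooth metrics that are asymptotic but not at bounded distance. This settles the Riemannian Burago–Margulis problem for fundamental groups of polynomial growth and answers a question of Fujiwara. We also classify the rough isometries of sub-Riemannian Lie groups of nilpotency step 2.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Main results. 4. Consequences and rough isometries in step 2.

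## 1. Introduction

Let $M$ be a closed Riemannian manifold whose fundamental group has polynomial growth. By theorems of Gromov [Gr1] and Pansu [Pa], its universal cover $X$ has a unique asymptotic cone, which is a sub-Finsler Carnot group. We study how well this cone approximates $X$.

Two metrics on a set are *asymptotic* if their ratio tends to $1$ at large distances. They are *at bounded distance* if their difference is bounded. A *rough isometry* is a map with coarsely dense image that changes distances by a bounded additive amount. Two spaces admit one exactly when their Gromov–Hausdorff distance is finite.

For virtually abelian fundamental groups, Burago [Bu] proved that $X$ is roughly isometric to its cone and that asymptotic periodic metrics are at bounded distance. Gromov [Gr2, §2.C] raised the question for nilpotent groups, and Burago and Margulis [BM] conjectured that the second statement holds in general.

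Positive answers are known in three cases:

- word metrics on the Heisenberg group, by Krat [Kr];
- word metrics and left-invariant sub-Finsler metrics on non-singular groups of step 2, by Tashiro [Ta];
- left-invariant sub-Riemannian metrics on all groups of step 2, by Le Donne, Nalon, Nicolussi Golo and Ryoo [LNNR].

Counterexamples are known for word metrics on $H_3(\mathbb Z)\times\mathbb Z$ [Br, BL] and for left-invariant metrics on the Engel group [LNNR]. They rely on abnormal geodesics of the cone. See [LNT] for recent error bounds for left-invariant metrics.

Burago's theorem, however, concerns arbitrary metrics on the compact quotient. To our knowledge, this case was open even for the Heisenberg group, whose cone has no abnormal geodesics. Our first result decides it for every group of polynomial growth.

**Theorem 1.1.** *Let $M$ be a closed connected manifold whose fundamental group has polynomial growth, and let $X$ be its universal cover. The following are equivalent:*

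1. *$\pi_1(M)$ is virtually abelian.*
2. *Any two smooth Riemannian metrics on $M$ that are asymptotic on $X$ are at bounded distance on $X$.*
3. *For every real-analytic Riemannian metric on $M$, the space $X$ is at finite Gromov–Hausdorff distance from its asymptotic cone.*
4. *For every real-analytic Riemannian metric on $M$, the space $X$ is roughly isometric to some simply connected nilpotent Lie group with a left-invariant sub-Finsler metric.*

In particular, Burago's theorem fails on the three-dimensional Heisenberg nilmanifold. In (4) we allow every rough isometry and every left-invariant geodesic metric, so no better choice of model repairs the statement. Moreover, the counterexamples persist in families.

**Theorem 1.2.** *Let $M$ be as in Theorem 1.1, with $\pi_1(M)$ not virtually abelian. There is a continuous family of smooth metrics on $M$, parametrized by $[-1,1]^3$, with the following property. Every continuous family sufficiently $C^\infty$-close to it contains a metric for which $X$ is not roughly isometric to any simply connected sub-Finsler nilpotent Lie group.*

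Fujiwara [Fu, Question 4] asked whether a lattice in a strictly non-singular nilpotent Lie group, with any proper coarsely geodesic invariant metric, is roughly isometric to its cone; see also [Ta, Question 1.1]. The answer is negative for every non-abelian lattice.

**Corollary 1.3.** *Every lattice in a non-abelian simply connected nilpotent Lie group has a proper, coarsely geodesic, left-invariant metric for which it is not roughly isometric to its asymptotic cone.*

To prove these results we place in $M$ two negatively curved handlebodies, separated by a region that is expensive to cross. Closed geodesics of classes $a^kb$ run in the first handlebody for even $k$ and in the second for odd $k$. When three numerical invariants of the handlebodies agree, each is alternately the more efficient one along an infinite sequence of directions. In an abelian cover, one can reorder the pieces of a path and cross the expensive region only a bounded number of times. In a nilpotent cover, the endpoint records an enclosed area, and this area forces the order.

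Cheap channels in an expensive background go back to Hedlund [He]; see also [Ba]. The corners of the stable norm of a hyperbolic punctured torus were studied by McShane and Rivin [MR]. Length expansions near a homoclinic orbit are familiar from spectral rigidity, for instance [BDKL]. The idea of averaging a quasi-isometry over an amenable group is due to Shalom [Sh].

In [LNNR, §4.6], the authors construct exotic rough isometries in step 2 and leave their classification open, even for the Heisenberg group. Our last result provides it.

**Theorem 1.4.** *Let $G$ be a simply connected Lie group of nilpotency step 2, with Lie algebra $\mathfrak g$ and a left-invariant sub-Riemannian metric $d$. Let $d_\infty$ be the canonical asymptotic metric of [LNNR]. A self-map of $(G,d)$ is a rough isometry if and only if it is at bounded distance from a map*
$$p\mapsto I\big(p\cdot\exp\psi(p)\big),$$
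*where $I$ is an isometry of $d_\infty$ and $\psi\colon G\to[\mathfrak g,\mathfrak g]$ satisfies $|\psi(p)-\psi(q)|\le C(1+d(p,q))$ for some $C$.*

Section 2 recalls stable norms, correctors and areas. Section 3 constructs the metrics and proves Theorems 1.1 and 1.2. Section 4 contains the proofs of Corollary 1.3 and Theorem 1.4.

## 2. Preliminaries

### 2.1. Periodic metrics and stable norms

Let $M$ and $X$ be as in Theorem 1.1. By [Gr1], the group $\pi_1(M)$ has a torsion-free nilpotent normal subgroup $\Gamma$ of finite index. We take it to preserve the orientation of $X$. Set
$$M_0=X/\Gamma,\qquad V=(\Gamma/[\Gamma,\Gamma])\otimes\mathbb R .$$
We write $[h]\in V$ for the class of $h\in\Gamma$, and likewise for closed curves in $M_0$. Fix a smooth map $\pi\colon X\to V$ with $\pi(hx)=\pi(x)+[h]$. Its differential descends to $M_0$. All curves are Lipschitz.

The *stable norm* of a metric on $M$ is the norm $\|\cdot\|$ on $V$ whose dual unit ball is
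$$\{\lambda\in V^*:\ \lambda([\gamma])\le \operatorname{len}(\gamma)\text{ for every closed curve }\gamma\text{ in }M_0\}.$$
We use the following results.

- **(B)** [Bu]. If $\Gamma$ is abelian, then $d(x,x')-\|\pi x-\pi x'\|$ is bounded.
- **(P)** [Pa, Br]. As $r\to\infty$, the spaces $(X,d/r)$ converge to a sub-Finsler Carnot group with abelianization $(V,\|\cdot\|)$, and $\pi/r$ converges to the abelianization map. Metrics with the same stable norm are asymptotic. The same convergence holds for a simply connected sub-Finsler nilpotent Lie group, with the quotient norm on its abelianization.
- **(K)** [KL]. An isometry between sub-Finsler Carnot groups that fixes the identity is a group isomorphism.

### 2.2. Correctors

Let $\theta$ be a one-form and $u$ a Lipschitz function. We say that $\theta+du$ *has norm at most $\kappa$ on a set $S$* if, for every curve $\gamma$,
$$|\theta(\dot\gamma)+(u\circ\gamma)'|\le\kappa|\dot\gamma|$$
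at almost every time at which $\gamma$ is in $S$. The next lemma is the standard construction of subsolutions in weak KAM theory.

**Lemma 2.1.** *Let $W$ be a compact connected Riemannian manifold, possibly with boundary. Let $\theta$ be a closed one-form with $\int_\gamma\theta\le\kappa\operatorname{len}(\gamma)$ for all closed curves. Then there is a $(\kappa+\sup|\theta|)$-Lipschitz function $u$, vanishing at some point, such that $\theta+du$ has norm at most $\kappa$.*

*Proof.* Let $u(x)$ be the infimum of $\kappa\operatorname{len}(\gamma)-\int_\gamma\theta$ over curves from a base point to $x$. Closing up these curves shows that $u$ is finite, and $u$ vanishes at the base point. Concatenation gives $\int_\gamma\theta+u(x')-u(x)\le\kappa\operatorname{len}(\gamma)$ for every curve from $x$ to $x'$. ∎

Applied on $M_0$, the lemma gives
$$\|\pi x-\pi x'\|\le d(x,x')+C.\tag{2.1}$$

### 2.3. Areas

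Given an alternating form $\omega$ on $V$ and a curve $\sigma$ in $V$, set
$$\operatorname{Area}(\sigma)=\tfrac12\int\omega\big(\sigma-\sigma(0),\dot\sigma\big).$$
Suppose that $\sigma,\sigma'\colon[0,L]\to V$ have bounded speed and the same initial point. Integration by parts gives
$$|\operatorname{Area}(\sigma')-\operatorname{Area}(\sigma)|\le C\Big(\int_0^L|\sigma'-\sigma|+L\,|\sigma'(L)-\sigma(L)|\Big).\tag{2.2}$$

**Lemma 2.2.** *If $\Gamma$ is not abelian, there is $\omega\neq0$ such that any two curves $\gamma,\gamma'$ in $X$ with the same endpoints satisfy*
$$|\operatorname{Area}(\pi\gamma)-\operatorname{Area}(\pi\gamma')|\le C\big(\operatorname{len}(\gamma)+\operatorname{len}(\gamma')\big).$$

*Proof.* The Malcev completion of $\Gamma$ has a quotient $V\times\mathbb R$ with product
$$(v,z)(v',z')=\big(v+v',\,z+z'+\tfrac12\omega(v,v')\big),\qquad\omega\ne0.$$
A partition of unity extends $\pi$ to an equivariant map $(\pi,z)\colon X\to V\times\mathbb R$. The form $dz-\frac12\omega(\pi,d\pi)$ is $\Gamma$-invariant, hence bounded. Integrate it along both curves. ∎

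## 3. Main results

Until Section 3.5 we assume that $\pi_1(M)$ is not virtually abelian. Then $\Gamma$ is not abelian and $\dim M\ge3$.

### 3.1. A negatively curved model

Let $Z$ be the hyperbolic space of curvature $-4$ and dimension $\dim M-2$ (a line if $\dim M=3$). Let $\varrho$ be the distance from a point of $Z$. Equip $Y=\mathbb H^2\times Z$ with the *model metric*
$$\cosh^2(2\varrho)\,g_{\mathbb H^2}+g_Z .$$
Its curvatures lie in $[-4,-1]$. The plane $\mathbb H^2=\{\varrho=0\}$ is totally geodesic, and the mixed curvatures along it equal $-4$.

Let $a,b$ be translations of $\mathbb H^2$ of length $\tau$ whose axes meet perpendicularly at a point $o$. For large $\tau$ they freely generate a convex cocompact group. A reduced word determines a broken geodesic made of translates of $[o,ao]$ and $[o,bo]$, called $a$-edges and $b$-edges. Its angles are $\pi/2$ or $\pi$. Hence there is $C_0$, independent of $\tau$, such that:

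- **(H1)** The geodesic with the same endpoints as a bi-infinite reduced word passes, in order, within $C_0$ of the midpoints of its edges.
- **(H2)** The midpoints of two consecutive $b$-edges, separated by $|k|$ $a$-edges, are at distance at least $(|k|+1)\tau-C_0$.

For $i\in\{0,1\}$ put
$$A=a^2,\qquad B=a^ib,\qquad F_i=\langle A,B\rangle .$$
Let $j(w)$ and $y(w)$ be the exponent sums of $a$ and $b$ in $w\in F_i$.

We consider $F_i$-invariant metrics $g$ on $Y$ that equal the model outside a fixed compact set modulo $F_i$. We call $g$ *admissible* if it lies in a sufficiently small $C^\infty$-neighborhood of the model. Such a metric has curvature at most $-1/2$. By the Morse lemma and compactness, its complete geodesics are uniformly close to those of the model.

Let $2\ell$ be the translation length of $A$ for $g$. Let $\beta^\pm$ be the Busemann functions at the fixed points $A^{\pm\infty}$, normalized by $\beta^+(o)=0$ and by $\beta^++\beta^-=0$ on the axis. Define $R_m$ by
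$$d_g(z,A^mz')=2m\ell+\beta^+(z)+\beta^-(z')+R_m(z,z').\tag{3.1}$$

**Lemma 3.1.** *There are $\mu\in(0,1)$ and a continuous function $\rho$ on $Y\times Y$, depending continuously on $g$, such that*
$$\mu^{-2m}R_m\to\rho\quad\text{as }m\to+\infty,$$
*uniformly on compact sets and uniformly in $g$. The value $\rho(z,z')$ depends only on the geodesic through $z$ ending at $A^{+\infty}$ and the geodesic through $z'$ ending at $A^{-\infty}$.*

*For the model, $\ell=\tau$ and $\mu=e^{-\tau}$. Moreover, $\rho$ and all $R_m$, $m\in\mathbb Z$, are then positive at pairs of points of $\mathbb H^2$ lying strictly on opposite sides of the axis.*

*Proof.* Let $\Pi$ be a small disc normal to the model axis at $o$. Use coordinates on $\Pi$ centered at its intersection with the $g$-axis.

Follow the ray from a point of $\Pi$ to $A^{+\infty}$ until it meets $A\Pi$, and then apply $A^{-1}$. This defines a contraction $S^+$ of $\Pi$. By the stable manifold theorem, it is smooth and depends continuously on $g$ in the $C^2$ topology. For the model, its differential at $0$ has the simple eigenvalue $e^{-2\tau}$, and its other eigenvalues equal $e^{-4\tau}$. For admissible $g$ it therefore has a simple dominant eigenvalue $\mu^2>0$. The analogous contraction $S^-$ for $A^{-\infty}$ has the same eigenvalues, because the Poincaré map is symplectic.

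For large $p$, let $x_p^+$ be the point where the ray from $A^{-p}z$ to $A^{+\infty}$ meets $\Pi$. Let $x_p^-$ be the point where the ray from $A^pz'$ to $A^{-\infty}$ meets $\Pi$. Then $x^\pm_{p+1}=S^\pm x_p^\pm$, so $x_p^\pm=O((\mu^2+\varepsilon)^p)$ for a small $\varepsilon>0$. The quadratic terms of $S^\pm$ are thus summable after division by $\mu^{2p}$. Hence the limits
$$s^\pm=\lim_p\mu^{-2p}x_p^\pm$$
exist, uniformly in all parameters.

Write $m=p+p'$ with $|p-p'|\le1$, and consider on $\Pi$ the functions
$$f=d_g(A^{-p}z,\cdot)+\beta^+-\beta^+(A^{-p}z),\qquad f'=d_g(A^{p'}z',\cdot)+\beta^--\beta^-(A^{p'}z').$$
They are nonnegative and vanish at $x_p^+$ and $x_{p'}^-$, respectively. The geodesic from $A^{-p}z$ to $A^{p'}z'$ crosses $\Pi$ at a point tending to $0$. Therefore
$$R_m(z,z')=\min_\Pi\,(f+f'-\beta^+-\beta^-).$$

Let $\mathcal H$ be the Hessian of $(\beta^++\beta^-)|_\Pi$ at $0$. It is positive definite. In pinched negative curvature, Busemann functions are $C^2$, and distance functions from points tending to an ideal point converge to them in $C^2_{\rm loc}$, up to additive constants [HI]. This convergence is uniform in $g$, since the Hessians solve Riccati equations with uniformly negative curvature. So the Hessians of $f$ and $f'$ near $0$ are $\mathcal H+o(1)$. Minimizing the resulting quadratic expression gives
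$$R_m=-\mathcal H(x_p^+,x_{p'}^-)+o(\mu^{2m}).$$
We take $\rho=-\mathcal H(s^+,s^-)$.

For the model and $z,z'$ as in the statement, $s^+$ and $s^-$ are nonzero vectors tangent to $\mathbb H^2$ with opposite directions. Thus $\rho>0$. The segment from $z$ to $A^mz'$ meets the axis at a point $x$. Adding
$$d(z,x)>\beta^+(z)-\beta^+(x),\qquad d(x,A^mz')\ge\beta^-(A^mz')-\beta^-(x)$$
gives $R_m>0$. ∎

Write $|w|_g$ for the translation length of $w\in F_i$.

**Lemma 3.2.** *For large $\tau$, there are positive continuous functions $\chi,\mathsf e$ of the admissible metric $g$ with the following properties. Put*
$$T_k=k\ell+\chi,\qquad E_k=\mathsf e\,\mu^k,\qquad t(w)=\ell\,j(w)+\chi\,y(w).$$

*(a) As $k\to\infty$ with $k\equiv i \pmod 2$, we have $|a^kb|_g=T_k+(1+o(1))E_k$.*

*(b) For every $g$ and $\varepsilon\in(0,1)$ there is $\eta>0$ such that*
$$(1-\delta)\,t(w)+r\,y(w)\le|w|_g\quad\text{for all }w\in F_i,$$
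*whenever $0\le\delta\le\eta$, $|r|\le\eta$, and $r\le\delta T_k+(1-\varepsilon)E_k$ for all positive $k\equiv i\pmod 2$.*

*For the model, $\chi=2\log\cosh(\tau/2)$ and $\mathsf e=2\tanh^2(\tau/2)$, for both values of $i$.*

*Proof.* Let $D^0\subset\mathbb H^2$ be the closed $C_0$-ball around the midpoint of $[a^io,a^ibo]$. For large $\tau$, the balls $D^0$ and $B^{-1}D^0$ lie strictly on opposite sides of the axis of $a$. Let $D$ be a small compact neighborhood of $D^0$ in $Y$. Define
$$G(x)=\beta^+(B^{-1}x)+\beta^-(x),\qquad \psi(x)=\tfrac12\big(\beta^+(B^{-1}x)-\beta^-(x)\big).$$
The function $G$ attains its minimum exactly on the geodesic $\mathfrak h$ from $A^{-\infty}$ to $BA^{+\infty}$. This geodesic meets $D$ by (H1). For $x_0\in\mathfrak h$ set
$$\chi=\min G-i\ell,\qquad \mathsf e=\mu^{-i}\rho(B^{-1}x_0,x_0).$$
By Lemma 3.1, $\mathsf e$ is positive and does not depend on $x_0$.

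For powers of $A$, assertion (b) is clear. Any other closed geodesic passes in order through one translate of $D$ for each $b$-edge of its word. Choosing a point at each passage cuts the geodesic into *blocks*. A block corresponds to a subword $b^sa^kb^{s'}$ with $s,s'=\pm1$, and its endpoints correspond to points $x,x'\in D$. Define its *excess* as
$$\text{length}-k\ell-\tfrac{s+s'}2\,\chi-\psi(x)+\psi(x').$$
The excesses add up to $|w|_g-t(w)$.

Suppose first that $s=s'=1$. Then $k=2m+i$, the length is $d_g(B^{-1}x,A^mx')$, and the excess equals
$$\tfrac12\big(G(x)-\min G\big)+\tfrac12\big(G(x')-\min G\big)+R_m(B^{-1}x,x').\tag{3.2}$$
If $D$ and the admissible neighborhood are small, the last term is positive for every $m$. For large positive $m$ this follows from the uniformity in Lemma 3.1. For large negative $m$ we have $R_m\ge4|m|\ell-C$. The finitely many remaining cases follow from the model by continuity.

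Now fix $g$ and $\varepsilon$. For $k$ larger than some $k_1$, the excess (3.2) is at least $(1-\varepsilon)E_k$. Indeed, if $x$ and $x'$ are both close to $\mathfrak h$, we apply Lemma 3.1. Otherwise the first two terms have a positive lower bound. For $k\le k_1$, the excess is at least $\eta'(1+k^-)$ for some $\eta'>0$, where $k^-=\max(-k,0)$.

This proves the lower bound in (a), and taking $x=x'\in\mathfrak h$ gives the upper bound. The values for the model follow from (a) and the trace identity
$$\cosh(|a^kb|/2)=\cosh(k\tau/2)\cosh(\tau/2).$$

Suppose next that $s+s'\le0$. For the model, (H2) shows that the excess is at least $\tau-6C_0+2\tau k^-$. The length of the block has the form $d_g(z,A^mz')$ with $z,z'\in D\cup B^{-1}D$. By Lemma 3.1 for $A$ and $A^{-1}$, the quantity $d_g(z,A^mz')-2|m|\ell$ is continuous in $g$, uniformly in $m$. So for large $\tau$ and admissible $g$, the excess is at least $1+k^-$.

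Finally, $|w|_g-(1-\delta)t(w)-r\,y(w)$ is the sum over the blocks of
$$\text{excess}+\delta\big(k\ell+\tfrac{s+s'}2\chi\big)-r\,\tfrac{s+s'}2 .$$
For $s=s'=1$ and $k>k_1$, this is nonnegative by hypothesis. For all other blocks it is nonnegative when $\eta$ is small. ∎

### 3.2. Construction of the metrics

Fix $\omega$ as in Lemma 2.2. The finite group $\pi_1(M)/\Gamma$ acts on $V$. Choose an invariant inner product that is rational on the lattice $[\Gamma]$.

Choose $u_*\in[\Gamma]$ such that $\omega(u_*,\cdot)\ne0$ and $fu_*\ne\pm u_*$ unless $f$ acts as $\pm\mathrm{id}$. This only requires avoiding finitely many proper subspaces. Choose $v_*\in[\Gamma]$ orthogonal to $u_*$ with $\omega(u_*,v_*)\neq0$.

Take $\tau$ large, so that the model values satisfy $\mu<1/100$ and $\chi/\ell\in\mathbb Q$. For a large integer $m$ with $m\chi/\ell\in\mathbb Z$, define
$$\iota(j,y)=m\big(j+\tfrac{\chi}{\ell}y\big)u_*+yv_*,\qquad \xi_0=\frac{\ell\,\langle u_*,\cdot\rangle}{m|u_*|^2}.$$
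Then $\xi_0\iota(j,y)=\ell j+\chi y$. If $f$ does not act as $\pm\mathrm{id}$, then
$$|\xi_0(f\iota(j,y))|\le\kappa\,|\ell j+\chi y|+C|y|/m,$$
where $\kappa<1$ and $C$ do not depend on $m$. Lemma 3.2(b) gives $|t(w)|\le|w|$, and clearly $|y(w)|\le C|w|$. So, for large $m$, the left side at $(j(w),y(w))$ is at most a fixed fraction of $|w|$.

Let $W_i$ be a compact handlebody neighborhood of the convex core of $Y/F_i$. Since $\dim M\ge3$ and $\Gamma$ preserves orientation, we can embed $W_0$ and $W_1$ disjointly in $M$ so that their loops lie in $\Gamma$ and have classes $\iota(j(w),y(w))$.

Embed also finitely many further neighborhoods of the core of $Y/\langle a\rangle$, disjoint from the others, whose cores lie in $\Gamma$ and span $V$. Scale their metrics so that $|\xi_0(f[\gamma])|\le\frac12\operatorname{len}(\gamma)$ for their closed curves and for all $f$.

Let $W$ be the union of all these sets. Let $g^0$ be a metric on $M$ that equals the chosen metrics near $W$. Choose a compact neighborhood $K$ of the cores and an open set $U$ with
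$$K\subset U\subset\overline U\subset\operatorname{int}W.$$

From now on, $g$ lies in a small $C^\infty$-neighborhood $\mathcal U$ of $g^0$. Interpolating with the models outside $W$ turns $g|_W$ into complete negatively curved metrics whose closed geodesics lie in $K$. In particular we obtain invariants $\ell_i,\chi_i,\mu_i,\mathsf e_i$ for $i=0,1$. We may assume that $\mu_i\le1/10$ and $\mathsf e_0/\mathsf e_1\in[1/2,2]$. We call $g$ **balanced** if
$$\ell_0=\ell_1,\qquad\chi_0=\chi_1,\qquad\mu_0=\mu_1.$$

For $\Lambda\ge1$, fix a smooth function $\varphi_\Lambda\ge1$ that equals $1$ on $K$ and $\Lambda$ outside $U$. Set
$$g_\Lambda=\varphi_\Lambda^2\,g,$$
and let $d_\Lambda$ be the induced distance on $X$.

The preimage of $W$ in $M_0$ is a union of copies of its components. The loops in a copy of $W_i$ have classes $f\iota(j,y)$ for some fixed $f$. We call the copy *principal of parity $i$* if $f$ acts as $\pm\mathrm{id}$. By construction, there is $\kappa_0\in[1/2,1)$ such that
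$$\lambda([\gamma])\le\kappa_0\operatorname{len}_g(\gamma)\tag{3.3}$$
for every closed curve in a non-principal copy, every $g\in\mathcal U$, and every $\lambda$ close to $\xi_0$.

Write $V=P\oplus Q$, where $P$ is the image of $\iota$ and $Q$ is its $\omega$-orthogonal complement. Loops in principal copies have classes in $P$. We may therefore choose $\pi$ so that its $Q$-component is locally constant above these copies.

**Lemma 3.3.** *There are $C$ and $\Lambda_0$, independent of $g\in\mathcal U$, with the following property. Let $\lambda\in V^*$. Suppose that for each copy $W'$ there is $\kappa(W')\in[1/2,1]$ with $\lambda([\gamma])\le\kappa(W')\operatorname{len}_g(\gamma)$ for all closed curves in $W'$. Then there is a Lipschitz function $u$ on $M_0$, with $|u|\le C$, such that for all $\Lambda\ge\Lambda_0$ the $g_\Lambda$-norm of $\lambda\circ d\pi+du$ is:*

- *at most $\kappa(W')$ on the part of $W'$ above $U$;*
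- *at most $1/2$ above $M\setminus U$.*

*Moreover, the metrics $g_\Lambda$ with $\Lambda\ge\Lambda_0$ all have the same stable norm.*

*Proof.* The covector $\lambda$ is uniformly bounded, since loops in $W$ span $V$. Apply Lemma 2.1 on each copy. Multiply the resulting functions by a fixed cutoff that equals $1$ near $\overline U$ and is supported in $W$. The form $\lambda\circ d\pi+du$ then has uniformly bounded $g$-norm. This proves the first assertion for large $\Lambda_0$.

Every homotopically nontrivial closed curve in a copy is homotopic to a closed geodesic above $K$ of no greater length, and $g_\Lambda=g$ on $K$. So any $\lambda$ in the dual unit ball of one $g_\Lambda$ satisfies the hypothesis with $\kappa=1$. By the first assertion, it lies in the dual unit ball of all of them. ∎

**Lemma 3.4.** *There is a family $g^s=(1+s_1f_1+s_2f_2+s_3f_3)g^0$ in $\mathcal U$, with $s$ in a closed box, such that every sufficiently close continuous family contains a balanced metric.*

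*Proof.* We take all $f_j$ supported near $W_1$, as follows.

- The function $f_1$ equals $1$ near $W_1$.
- The function $f_2\ge0$ vanishes near the closed geodesic of $A$ and is positive at a point of the projection of $\mathfrak h$.
- Near the closed geodesic of $A$, the function $f_3$ is the squared distance to it.

That closed curve remains a geodesic, so $\ell_1-\ell_0$ has the sign of $s_1$.

When $s_1=0$, the curvature of $\mathbb H^2$ along this geodesic becomes $-1-s_3$. Thus $\mu_1=\exp(-\tau\sqrt{1+s_3})$, and $\mu_0-\mu_1$ has the sign of $s_3$.

When $s_1=s_3=0$ and $s_2$ is small, $\chi_1-\chi_0$ has the sign of $s_2$. Indeed, $\chi_1=\lim(|a^kb|-k\ell_1)$ along odd $k$. For large $k$, both the old and the new closed geodesics of $a^kb$ run for a definite length where $f_2$ is bounded below. Testing each metric on the geodesic of the other gives the sign.

Choose the sides of the box in the order $s_2,s_3,s_1$, each sufficiently small given the preceding ones. The three differences then have strict opposite signs on the corresponding opposite faces. This persists for nearby families, and the Poincaré–Miranda theorem gives a common zero. ∎

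### 3.3. Arcs that cannot be followed at bounded cost

Put $v_k=\iota(k,1)$. Let $\gamma_k$ be the closed geodesic of $a^kb$ in the handlebody $W_i$ with $i\equiv k \pmod 2$.

**Proposition 3.5.** *There are $c_1,C_1>0$ with the following property. Let $g\in\mathcal U$ be balanced, $N\ge2$ and $\Lambda^*\ge\Lambda_0$. For large $n$ there is a polygonal arc $\sigma_n$ in $P$, starting at $0$, with successive sides*
$$m_{n+1}v_{n+1},\ \dots,\ m_{n+N}v_{n+N}\qquad(m_k\in\mathbb Z_{>0}),$$
*such that the following holds for $L_n=\sum m_k\operatorname{len}(\gamma_k)$.*

*Fix $D\ge1$ and take $n$ sufficiently large. Let $\gamma$ be a curve in $X$ from $x$ to $x'$ such that:*

- *$\operatorname{len}_g(\gamma)\le nL_n$;*
- *the endpoints of $\pi\gamma$ are within $D$ of those of $\sigma_n$;*
- *$|\operatorname{Area}(\pi\gamma)-\operatorname{Area}(\sigma_n)|\le n^2L_n$.*

*Then, for all $\Lambda\in[\Lambda_0,\Lambda^*]$,*
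$$d_\Lambda(x,x')\ge L_n+(c_1\Lambda-C_1)N-C_1D.\tag{3.4}$$

Note that the stable length of $\sigma_n$ is at most $L_n$.

*Proof.* Let $\ell,\chi,\mu$ be the common values of the invariants. Put $T_k=k\ell+\chi$, and put $E_k=\mathsf e_i\mu^k$ for $k\equiv i \pmod 2$. Then $E_{k+1}\le E_k/5$.

Use on $P$ the coordinates $t=\ell j+\chi y$ and $y$, and extend them by zero on $Q$. Thus $v_k=(T_k,1)$. After rescaling, $\omega=dt\wedge dy+\omega|_Q$. Choose $\zeta\in V^*$ vanishing on $P$ such that $\xi=\zeta+t$ is close to $\xi_0$.

We will fix a large $R$, then a small $\varepsilon\le1/2$, and finally let $n\to\infty$.

*Step 1: covectors.* Define $\lambda_k=\zeta+(1-\delta_k)t+r_ky$ by
$$r_k=\delta_kT_p+(1-\varepsilon)E_p\qquad\text{for }p=k,\,k+1.$$
Then, with constants independent of $\varepsilon$,
$$\delta_k\asymp\mu^k,\qquad r_{k-1}-r_k=(\delta_{k-1}-\delta_k)T_k\asymp k\mu^k,\qquad r_k\to0 .$$
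The sequence $E_p$ is convex, so $r_k\le\delta_kT_p+(1-\varepsilon)E_p$ for all $p$. For large $k$, Lemma 3.2(b) allows $\kappa=1$ for $\lambda_k$ on all principal copies.

Let $\nu_k=\frac12(\lambda_{k-1}+\lambda_k)$. Convexity gives
$$T_p+(1-\varepsilon)E_p-\nu_k(v_p)\ge c\mu^k|p-k|.$$
For positive $p\neq k$ we also have $\nu_k(v_p)\le Ck|p-k|$. Hence, for a small $c'>0$, Lemma 3.2(b) applies to $(1+c'\mu^k/k)\nu_k$ for the parity different from that of $k$. So for $\nu_k$ we may take $\kappa=1-c\mu^k/k$ on the principal copies of that parity, and $\kappa=1$ on the other principal copies.

On non-principal copies we take $\kappa=\kappa_0$, by (3.3). We call the covectors $\dots,\lambda_{k-1},\nu_k,\lambda_k,\dots$ *nodes*. For each node $\nu$, let $u_\nu$ be the function given by Lemma 3.3.

Linear interpolation between consecutive nodes defines covectors $\lambda^r=\zeta+h(r)t+ry$. They satisfy
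$$\lambda^r(v_k)=T_k+(1-\varepsilon)E_k\qquad\text{for }r\in[r_k,r_{k-1}].\tag{3.5}$$

*Step 2: the arc.* Set
$$\vartheta=\mu^{2(n+N)}/R,\qquad r(t)=r_n-\vartheta t,\qquad m_k=\Big\lfloor\frac{r_{k-1}-r_k}{\vartheta T_k}\Big\rfloor\asymp\frac{\mu^k}{\vartheta}.$$
This defines $\sigma_n$. Let $T=\sum m_kT_k$ be its extent in $t$. We have
$$\sum m_kE_k\le CR\mu^{-2N},\qquad \vartheta L_n=O(n\mu^n).\tag{3.6}$$
In particular, by Lemma 3.2(a), $L_n-T$ is bounded independently of $n$.

Consider the one-form $\alpha=\zeta+h(r(t))\,dt+r(t)\,dy$. The corners of $\sigma_n$ occur within $O(Nn)$ of the times at which $r(t)=r_k$. This discrepancy changes $\int_{\sigma_n}\alpha$ by $O(\vartheta N^3n^2)=o(1)$. So (3.5) gives
$$\int_{\sigma_n}\alpha=\sum m_k\big(T_k+(1-\varepsilon)E_k\big)+o(1)\ge L_n-1,\tag{3.7}$$
provided that $\varepsilon R\mu^{-2N}$ is small.

Consider any curve in the domain of $\alpha$, with displacement $\Delta$, along which $t$ goes from $t_0$ to $t_1$. Then
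$$\int\alpha=\zeta(\Delta)+\int_{t_0}^{t_1}h(r(t))\,dt+r(t_0)\Delta y-\vartheta\big(\operatorname{Area}_P+\tfrac12\Delta t\,\Delta y\big),\tag{3.8}$$
where $\operatorname{Area}_P$ is the area of its $P$-component.

*Step 3: a priori bounds.* Let $\gamma'$ be a $g_\Lambda$-minimizing geodesic from $x$ to $x'$. We may assume that its length is at most $L_n+\Lambda^*N$, since otherwise (3.4) holds for any $c_1\le1$. Then $\operatorname{len}_\Lambda(\gamma')-\xi(\pi x'-\pi x)$ is bounded independently of $n$.

Apply Lemma 3.3 to $\xi$, with $\kappa=1$ on principal copies and $\kappa=\kappa_0$ on the others. It follows that the length of $\gamma'$ outside the principal copies is bounded independently of $n$. So is the length of the $Q$-component of $\pi\gamma'$. Consequently there is $K'$, independent of $n$, such that every subarc of $\gamma'$ satisfies
$$\operatorname{len}_\Lambda\le\Delta t+K'.\tag{3.9}$$

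The times at which $\lambda^{r(t)}$ is a node cut $V$ into slabs. The slabs between $\lambda_{n-1}$ and $\lambda_{n+N+1}$ have widths $\asymp k\mu^k/\vartheta$, which tend to infinity with $n$. By (3.9), for large $n$ the curve $\pi\gamma'$ stays in these $2N+4$ slabs. Its $g_\Lambda$-length in each slab is at most twice the width.

By Lemma 2.2 and the bound on the $Q$-component, $\operatorname{Area}_P(\pi\gamma')$ differs from $\operatorname{Area}(\sigma_n)$ by $O(n^2L_n)$. Combining (3.6), (3.7) and (3.8), we obtain
$$\int_{\pi\gamma'}\alpha\ge L_n-CD.\tag{3.10}$$

*Step 4: calibration.* Write $\lambda^{r(t)}=\sum_\nu w_\nu(t)\,\nu$ with the piecewise linear interpolation weights. Put $u=\sum_\nu w_\nu(t\circ\pi)\,u_\nu$. Along $\gamma'$,
$$\pi^*\alpha+du=\sum_\nu w_\nu\,(\nu\circ d\pi+du_\nu)+\sum_\nu w_\nu'\,u_\nu\,dt .$$
In each slab, the last sum has norm at most $C$ divided by the width. By Step 3, its integral has absolute value at most $CN$. Here $C$ does not depend on $\Lambda$ or $N$.

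The first sum has $g_\Lambda$-norm at most $1$. Define its *deficit* on a subarc as the length of the subarc minus the integral of this sum. The deficit is nonnegative and additive.

For $n<k\le n+N$, let $I_k$ be the interval on which $w_{\nu_k}\ge1/2$. The curve $\gamma'$ crosses all these intervals. Choose $\lfloor N/2\rfloor$ disjoint subarcs, each crossing a pair $I_k,I_{k+1}$. We claim that each has deficit at least $c\Lambda$, with $c>0$ independent of $\Lambda$ and $N$.

Suppose that, while crossing $I_k$, the subarc avoids the parts above $U$ of all principal copies of the parity of $k$. The norm of the first sum is then at most $1-c\mu^k/k$ along a length at least $ck\mu^k/\vartheta$. The deficit is at least
$$c\mu^{2k}/\vartheta\ge cR\ge\Lambda^*$$
for large $R$. The same argument applies to $I_{k+1}$.

In the remaining case, the subarc visits principal copies of both parities above $U$. It therefore travels a $g_\Lambda$-length at least $c\Lambda$ above $M\setminus U$, where the norm is at most $1/2$. This proves the claim.

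Since $u$ is uniformly bounded, we conclude that
$$\operatorname{len}_\Lambda(\gamma')\ge\int_{\pi\gamma'}\alpha+c\Lambda\lfloor N/2\rfloor-CN.$$
Together with (3.10), this gives (3.4). ∎

### 3.4. Rough isometries on average

To rule out every rough isometry, we need a stability statement that holds in any nilpotency step.

**Lemma 3.6.** *Let $H$ be a simply connected nilpotent Lie group with a left-invariant sub-Finsler metric $d_H$. Let $\pi_H\colon H\to V_H$ be its abelianization, with the quotient norm. Let $\Phi\colon H\to X$ be a Borel rough isometry, for some Riemannian metric on $M$. Then there are a linear isometry $I$ of $V_H$ onto $V$, a mean $\mathbf m$ on bounded Borel functions on $H$, and a constant $C$, such that $w=\pi\Phi-I\pi_H$ satisfies*
$$\mathbf m_x\|w(xh)-w(x)\|\le C\qquad\text{for all }h\in H.$$

*Proof.* By (P), the rescalings of $\Phi$ converge, along some radii $r_j\to\infty$, to a pointed isometry of the cones. By (K), this isometry induces a linear isometry $I$ of the abelianizations. Thus $w=o(r_j)$ on the ball of radius $2r_j$.

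Let $\mathbf m$ be an ultralimit of the probability measures with densities proportional to $(1-d_H(e,x)/r_j)_+$. Right translation by a fixed $h$ changes these measures by $O(1/r_j)$ in total variation, because large balls are doubling. So $\mathbf m$ is right-invariant. Since $w=o(r_j)$, we also get
$$\mathbf m_x\big(w(xh)-w(x)\big)=0.$$

Identify $V_H$ with $V$ through $I$. Let $v$ be a point where the norm is differentiable, and let $\lambda$ be the derivative there. The function
$$|h|_\lambda=\mathbf m_x\,|\lambda(w(xh)-w(x))|$$
is symmetric and subadditive on $H$. By (2.1),
$$\lambda\big(w(xh)-w(x)\big)\le d_H(e,h)-\lambda(\pi_Hh)+C.$$
A function of mean zero that is bounded above by $M'\ge0$ has mean absolute value at most $2M'$. Therefore
$$|h|_\lambda\le2\big(d_H(e,h)-\lambda(\pi_Hh)+C\big).\tag{3.11}$$

Every $v'\in V$ has a lift $s(v')\in H$ with $d_H(e,s(v'))=\|v'\|$. Differentiability gives $\|jv+v'\|-\lambda(jv+v')\to0$ as $j\to\infty$. For large $j$, the element $s(jv+v')s(jv)^{-1}$ projects to $v'$ and, by (3.11), has $|\cdot|_\lambda\le4C+1$. So $|\cdot|_\lambda$ is bounded on a set $S$ that projects onto $V$.

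Each element of a quotient of consecutive terms of the lower central series of $H$ is a sum of boundedly many iterated brackets of elements of $V$. These brackets are represented by iterated commutators of elements of $S$. By induction along the series, every element of $H$ is a product of boundedly many elements of $S^{\pm1}$. Hence $|\cdot|_\lambda$ is bounded on $H$.

Finally, the derivatives of the norm span $V^*$, so finitely many choices of $\lambda$ suffice. ∎

### 3.5. Proof of the theorems

*Proof of Theorems 1.1 and 1.2.* By (B), condition (1) implies (2) and (3). By (P), condition (3) implies (4).

Assume that (1) fails. Fix $\Lambda\ge\Lambda_0$ with $c_1\Lambda\ge C_1+1$, and let $g\in\mathcal U$ be any balanced metric.

*Condition (2) fails.* Let $\Lambda'>\Lambda$. By Lemma 3.3 and (P), the distances $d_\Lambda$ and $d_{\Lambda'}$ are asymptotic. Apply Proposition 3.5 with $\Lambda^*=\Lambda'$.

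Form a loop in $M_0$ by running $m_k$ times around the lift of $\gamma_k$ of class $v_k$, for $k=n+1,\dots,n+N$ in order. Join these pieces to a base point by paths of bounded $g$-length. Lift the loop to a curve $\gamma$ in $X$, from a fixed point $x$ to a point $x'$. Then
$$d_\Lambda(x,x')\le L_n+C\Lambda N.$$
The curve $\pi\gamma$ has the same displacement as $\sigma_n$ and follows it within distance $O(n)$. By (2.2), the hypotheses of Proposition 3.5 hold for large $n$, with a fixed $D$. Thus
$$d_{\Lambda'}(x,x')-d_\Lambda(x,x')\ge(c_1\Lambda'-C_1-C\Lambda)N-C_1D.$$
Choose $\Lambda'$ so that the coefficient of $N$ is positive. Since $N$ is arbitrary, the difference is unbounded.

*The space $(X,d_\Lambda)$ is not roughly isometric to any group $H$ as in Lemma 3.6.* Suppose that $\Phi\colon H\to X$ is a rough isometry with constant $K_0$. We may assume that $\Phi$ is Borel. Let $I$, $w$ and $\mathbf m$ be as in Lemma 3.6.

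Parametrize $\sigma_n$ on $[0,L_n]$ with stable speed at most $1$. Lift $I^{-1}\sigma_n$ to a curve $h(s)$ in $H$ that starts at $e$ and has speed at most $1$. Subdivide $[0,L_n]$ by times $0=s_0<\dots<s_J=L_n$ with steps in $[1/2,1]$. For $z\in H$ put
$$e_j(z)=w(zh(s_j))-w(z)=\pi\Phi(zh(s_j))-\pi\Phi(z)-\sigma_n(s_j).$$
By Lemma 3.6, there is $z$ with
$$\|e_J(z)\|+\frac1J\sum_{j=1}^J\|e_j(z)\|\le C,$$
where $C$ does not depend on $N$ or $n$.

Join the successive points $\Phi(zh(s_j))$ by geodesics. Translate the resulting curve by an element of $\Gamma$ so that it starts in a fixed compact set. This curve has length $O(L_n)$. By (2.2), its projection has area $\operatorname{Area}(\sigma_n)+O(L_n)$. The endpoints of the projection are within a constant $D$, independent of $N$ and $n$, of those of $\sigma_n$.

For large $n$, Proposition 3.5 with $\Lambda^*=\Lambda$ applies to the endpoints $x,x'$ of this curve. It gives
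$$L_n+N-C_1D\le d_\Lambda(x,x')\le d_H(e,h(L_n))+K_0\le L_n+K_0 .$$
This is impossible for large $N$.

*Conclusion.* Let $g^s$ be the family of Lemma 3.4. Any family close to $\varphi_\Lambda^2g^s$ becomes, after division by $\varphi_\Lambda^2$, a family close to $g^s$. It therefore contains a metric $g_\Lambda$ with $g$ balanced. This proves Theorem 1.2.

The family $\varphi_\Lambda^2g^s$ is affine in $s$. Real-analytic tensors are $C^\infty$-dense, so we can approximate its four coefficients by real-analytic ones. The new family contains a real-analytic metric violating (4). ∎

## 4. Consequences and rough isometries in step 2

### 4.1. Lattices and Cayley graphs

*Proof of Corollary 1.3.* Let $\Gamma$ be such a lattice in $G$. It is not virtually abelian. Give $M=\Gamma\backslash G$ a metric violating Theorem 1.1(3), and fix $x\in X$. The metric $(h,h')\mapsto d(hx,h'x)$ on $\Gamma$ is proper, left-invariant and coarsely geodesic. The orbit map is a rough isometry, so $\Gamma$ and $X$ have the same cone, and neither is roughly isometric to it. ∎

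Stoll [St] proved that every word metric on a torsion-free nilpotent group of step 2 is at bounded distance from a left-invariant sub-Finsler metric on its Malcev completion. So our covers are not roughly isometric to any Cayley graph of such a group either.

### 4.2. Classification of rough isometries

We use two results of [LNNR], namely Theorem 1.1 and Corollary 3.2 there. The first implies that $d-d_\infty$ is bounded. The second states that
$$d(e,p\cdot\exp z)^2\le d(e,p)^2+C|z|\qquad\text{for }p\in G,\ z\in[\mathfrak g,\mathfrak g].\tag{4.1}$$
Our argument with norming functionals follows the pattern of the Hyers–Ulam theorem for Banach spaces; see [OS]. For shears as quasi-isometries, see [Xi].

*Proof of Theorem 1.4.* We may assume that $d=d_\infty$. Write $G=V\oplus[\mathfrak g,\mathfrak g]$ in exponential coordinates, where $V$ is the Euclidean horizontal space. Let $\pi$ be the projection to $V$.

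Let $\psi$ be as in the statement. After a bounded change we may assume it is continuous. The map $p\mapsto p\exp\psi(p)$ multiplies $p^{-1}q$ by a central element of size $O(1+d(p,q))$. By (4.1), it changes distances by a bounded amount. On each coset of $[G,G]$ it has the form $z\mapsto z+O(1+\sqrt{|z|})$, so it is onto by Brouwer's theorem. Hence it is a rough isometry.

Conversely, let $\Phi$ be a rough isometry with constant $K$. After a left translation, $\Phi(e)=e$.

*Step 1: images of lines.* Fix a unit vector $v\in V$ and put $c(s)=\Phi(\exp sv)$. For $s<s'$ write $c(s)^{-1}c(s')=\exp(u)\exp(z)$, with $u\in V$ and $z\in[\mathfrak g,\mathfrak g]$. Since $z$ is central, (4.1) gives, as $n\to\infty$,
$$d(c(-n),c(n))\le d(c(-n),c(s))+|u|+d(c(s'),c(n))+o(1).$$
Hence $|\pi c(s')-\pi c(s)|\ge s'-s-3K$.

Let $v'$ be a limit point of the unit vectors in the directions $\pi c(n)-\pi c(-n)$. Subtracting the contributions of the two outer parts gives
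$$\langle v',\pi c(s')-\pi c(s)\rangle\ge s'-s-5K.$$
So $\phi=\langle v',\pi\Phi\rangle$ satisfies $\phi(\exp sv)=s+O(K)$ and $|\phi(p)-\phi(q)|\le d(p,q)+K$.

*Step 2: the horizontal part.* Fix $p=(x,z)$. Lift from $p$ the broken line with vertices $x$, $(sv-x)/2$ and $sv$. Its endpoint differs from $\exp sv$ by a central element that is bounded as $|s|\to\infty$. By (4.1),
$$d(p,\exp sv)\le|s|-\operatorname{sign}(s)\langle v,x\rangle+o(1).$$
Letting $s\to\pm\infty$, we get $\phi(p)=\langle v,x\rangle+O(K)$, uniformly in $p$.

Apply this to the vectors $v$ of a basis. The corresponding vectors $v'$ are linearly independent, since no nonzero linear function of $x$ is bounded. Hence $\pi\Phi=I_1\pi+O(1)$ for a linear map $I_1$. By Step 1, $I_1$ is an isometry.

*Step 3: the vertical part.* Let $\gamma$ be a horizontal curve of length $L$ from $p$ to $q$, and put $\sigma=\pi\gamma-\pi p$. Cut $\gamma$ into steps of length at most one, multiply the increments of $\Phi$, and sum by parts as in (2.2). The vertical component of $\Phi(p)^{-1}\Phi(q)$ is then
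$$\tfrac12\int[I_1\sigma,I_1\dot\sigma]+O(1+L).\tag{4.2}$$

If $\sum[x_j,y_j]=0$, a concatenation of parallelograms with sides $rx_j$ and $ry_j$ lifts to a closed horizontal curve. Letting $r\to\infty$ in (4.2) gives $\sum[I_1x_j,I_1y_j]=0$. So $I_1$ extends to an automorphism $I$ of $G$, and $I$ is an isometry.

Replace $\Phi$ by $I^{-1}\Phi$, and write $\Phi(p)=p\exp(\psi(p))\exp(\epsilon(p))$ with $\psi(p)\in[\mathfrak g,\mathfrak g]$ and $\epsilon(p)\in V$. By Step 2, $\epsilon$ is bounded. Formula (4.2) for a geodesic from $p$ to $q$ now gives $|\psi(p)-\psi(q)|\le C(1+d(p,q))$. ∎

### 4.3. What remains open

We do not determine how fast the discrepancy grows for our analytic metrics. Our counterexample to Theorem 1.1(2) can be taken with one real-analytic metric, but we do not know whether both can be. Finally, our construction imposes three equations on the metric. We do not know whether Burago's theorem holds for a generic metric on the Heisenberg nilmanifold.
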